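\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\O{\mathcal{O}}
\def\B{\mathcal{B}}
\def\Y{\mathbf{Y}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Sp{\mathrm{Sp}}
\def\Mat{\mathrm{Mat}}
\def\Sym{\mathrm{Sym}}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}
\def\supp{\operatorname{supp}}
\def\Span{\operatorname{span}}
\def\val{\operatorname{val}}

\begin{document}

\title[Characters over non-Archimedean integers]{Irreducible characters of linear and symplectic groups over the integers of non-Archimedean locally compact fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

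\begin{abstract}
Let $\O$ be the ring of integers of a non-Archimedean local field and let $n\ge100$. We attach singular numbers to every irreducible representation of $\GL(n,\O)$ and, in odd residue characteristic, of $\Sp(n,\O)$. The main results, Theorems \ref{thm-GL} and \ref{thm-Sp}, bound the normalized character at an arbitrary element by an explicit product formed from the singular numbers of the representation and of the element. The exponents are sharp, and the bounds are uniform in $n$, in the field and in the level. In particular, for these groups the uniform character bound of Larsen and Tiep extends from finite fields to $\O$. We give applications to products of conjugacy classes, to word measures and to orbital integrals.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The normalized irreducible characters of a compact group often simplify as the group grows along a classical series. For symmetric and unitary groups this is the subject of the asymptotic character theory of Vershik and Kerov \cite{VK1,VK2}. Olshanski and Vershik \cite{OV} developed its flat version, in which characters are replaced by orbital integrals. For finite groups of Lie type the corresponding problem is to estimate the ratios $\chi(g)/\chi(1)$ uniformly. Following earlier work that includes \cite{Gl,BLST,GLT}, Larsen and Tiep \cite{LT} proved that
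\begin{equation}\label{eq-LT}
|\chi(g)|\le \chi(1)^{1-c\,\supp(g)/n}
\end{equation}
for finite quasisimple classical groups in dimension $n$. Here $c>0$ is absolute and $\supp(g)$ is the codimension of the largest eigenspace of $g$.

Over the ring of integers $\O$ of a non-Archimedean local field, the flat theory is due to Bufetov and Qiu \cite{BQ}. They showed that the ergodic bi-invariant measures on infinite matrices are indexed by sequences $k_1\ge k_2\ge\cdots$. The characteristic function of such a measure, at a matrix with singular numbers $l_j$, is
\begin{equation}\label{eq-BQ}
\prod_{i,j}q^{-(k_i+l_j)_+},
\end{equation}
where $q$ is the order of the residue field and $x_+=\max(x,0)$. On symmetric matrices, the modulus of the characteristic function is the square root of such a product. Much less is known about characters. Neretin \cite{Ner} described the representations of a group of infinite $p$-adic integer matrices, but those of $\GL(n,\O)$ have not been classified, and the problem is regarded as wild; see \cite{St}. So there is no formula from which asymptotics could be read off.

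We show that the product \eqref{eq-BQ} nevertheless controls all irreducible characters, already for finite $n$. We obtain:

(i) a sharp upper bound of the form \eqref{eq-BQ} for every irreducible character of $\GL(n,\O)$ at every element;

(ii) the same bound, with the square root, for $\Sp(n,\O)$.

As far as we know, no bounds of this kind, uniform both in $n$ and in the level of the representation, were available before.

Let $F$ be a non-discrete non-Archimedean locally compact field, with ring of integers $\O$ and uniformizer $\varpi$. Fix an additive character $\psi$ of $F$ that is trivial on $\O$ but not on $\varpi^{-1}\O$. Throughout the paper,
\[
n\ge100,\qquad m=\lfloor n/2\rfloor,\qquad r=\lfloor n/100\rfloor,
\]
and $G$ is one of the following groups of $n\times n$ matrices:
\begin{itemize}
\item $G=\GL(n,\O)$, with $F$ arbitrary;
\item $G=\Sp(n,\O)$, with $n$ even and $q$ odd.
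\end{itemize}
Representations are continuous, unitary and finite-dimensional. We write $\tau_\pi(g)=\tr\pi(g)/\dim\pi$. Since every representation of $G$ factors through some $\O/\varpi^h\O$, our results are equally statements about finite groups over these rings, uniform in $h$.

\subsection{Singular numbers of representations}
A matrix $A$ over $F$ can be brought to the form $\diag(\varpi^{-k_1},\varpi^{-k_2},\dots)$, with $k_1\ge k_2\ge\dots\ge-\infty$, by invertible row and column operations over $\O$. The numbers $k_i=k_i(A)$ are its \emph{singular numbers}. For a matrix $Y$ with entries in $F/\O$, we let $k_i(Y)\ge0$ be the positive parts of the singular numbers of any lift of $Y$.

Let $N\subset G$ be the abelian subgroup of matrices
\[
u(A)=\begin{pmatrix}1&A\\0&1\end{pmatrix},
\]
where $A\in\Mat(m,\O)$ in the linear case and $A\in\Sym(m,\O)$ in the symplectic case. For odd $n$ we embed $\GL(2m,\O)$ in the upper left corner. The characters of $N$ are $u(A)\mapsto\psi(\tr AY)$, where $Y\in\Mat(m,F/\O)$, respectively $Y\in\Sym(m,F/\O)$.

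\begin{defn}
Let $\pi$ be an irreducible representation of $G$. Let $Y_\pi$ be the random matrix obtained by choosing a character of $N$ with probability proportional to its multiplicity in $\pi$. The \emph{singular numbers of $\pi$} are
\[
k_i(\pi)=\max\{k_i(Y):\ \PP(Y_\pi=Y)>0\},\qquad 1\le i\le m.
\]
\end{defn}

Measuring a representation by its restriction to $N$ is Howe's idea of rank \cite{Ho}, used for finite groups by Gurevich and Howe \cite{GH}. The law of $Y_\pi$ is an invariant measure on matrices of the kind considered in \cite{BQ}. Irreducibility forces it to concentrate.

\begin{thm}\label{thm-conc}
With probability at least $1-q^{-3r}$, we have $k_i(Y_\pi)=k_i(\pi)$ for all $i\le r$.
\end{thm}

For $g\in\Mat(n,\O)$ and $1\le j\le n$, put
\[
v_j(g)=\sup_{z\in\O}\bigl(-k_j(g-z)\bigr)\in\{0,1,\dots,\infty\}.
\]
Thus $v_1(g)\le v_2(g)\le\cdots$, and $v_j(g)\ge h$ means that, modulo $\varpi^h$, the matrix $g$ is a scalar plus a matrix of rank less than $j$. In analogy with \eqref{eq-BQ}, set
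\[
\Phi_\pi(g)=\prod_{i=1}^r\prod_{j=1}^r q^{-(k_i(\pi)-v_j(g))_+}.
\]

\subsection{Characters of $\GL(n,\O)$}

\begin{thm}\label{thm-GL}
For every irreducible representation $\pi$ of $\GL(n,\O)$ and every $g\in\GL(n,\O)$,
\[
|\tau_\pi(g)|\le(1+3q^{-4r})\,\Phi_\pi(g).
\]
\end{thm}

\subsection{Characters of $\Sp(n,\O)$}

\begin{thm}\label{thm-Sp}
Let $q$ be odd. For every irreducible representation $\pi$ of $\Sp(n,\O)$ and every $g\in\Sp(n,\O)$,
\[
|\tau_\pi(g)|^2\le(1+3q^{-4r})\,\Phi_\pi(g).
\]
\end{thm}

Both bounds are asymptotically attained, whatever the representation. Put $\beta=1$ in the linear case and $\beta=1/2$ in the symplectic case.

\begin{prop}\label{prop-sharp}
Let $A=\diag(a_1,\dots,a_r,0,\dots,0)\in\Mat(m,\O)$. In the symplectic case, assume that the non-zero $a_j$ can be grouped in pairs $a,-a$. Then, for $g=u(A)$ and every irreducible $\pi$,
\[
\bigl|\tau_\pi(g)-\Phi_\pi(g)^\beta\bigr|\le2q^{-\beta r}.
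\]
\end{prop}

\begin{rem}
We have not optimized the number $100$. Some restriction on $n$ is needed, as the sign character of $\GL(2,\mathbb F_2)$ shows. Orthogonal and unitary groups, and symplectic groups over dyadic fields, are not treated here.
\end{rem}

\subsection{Dimensions, conjugacy classes, words and orbital integrals}
For $h\ge0$, put
\[
\lambda_h(\pi)=\sum_{i=1}^m(k_i(\pi)-h)_+,\qquad
S(h)=\{g\in G:\ \det g=1,\ g\equiv1\bmod\varpi^h\}.
\]
Put also $\supp(g)=\#\{j:v_j(g)=0\}$. This is the codimension of the largest eigenspace of $g\bmod\varpi$ over the residue field.

\begin{thm}\label{thm-dim}
Let $\pi$ be an irreducible representation of $G$ with character $\chi$. Then
\begin{equation}\label{eq-dim}
q^{n\lambda_0(\pi)/2500}\le\chi(1)\le q^{51n\lambda_0(\pi)}.
\end{equation}
For every $g\in G$, with $c=10^{-5}$,
\begin{equation}\label{eq-all}
|\tau_\pi(g)|\le\prod_{i=1}^m\prod_{j=1}^nq^{-c\,(k_i(\pi)-v_j(g))_+}.
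\end{equation}
In particular, $|\chi(g)|\le\chi(1)^{1-10^{-7}\supp(g)/n}$.
\end{thm}

For representations that factor through the residue field, the last inequality is a bound of the form \eqref{eq-LT}, obtained here without Deligne--Lusztig theory. The estimate \eqref{eq-all} also applies to elements that are scalar modulo a high power of $\varpi$.

Below, $C$ denotes an absolute constant, and densities are taken with respect to normalized Haar measure.

\begin{cor}\label{cor-class}
Let $g\in G$ be non-scalar, let $v=v_1(g)$ and let $s=\#\{j:v_j(g)=v\}$. If $t\ge Cn/s$, then the product of $t$ independent random conjugates of $g$ has a continuous density on the coset $g^tS(v)$, which differs from $1$ by at most $q^{-n}$. In particular, every element of the coset is a product of $t$ conjugates of $g$. The latter fails if $t<m/(2s)$.
\end{cor}

For finite simple groups, the covering statement is due to Liebeck and Shalev \cite{LS}, and mixing follows from \cite{LT}.

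\begin{cor}\label{cor-word}
Let $\omega$ be a non-trivial reduced word of length $l$, let $n\ge Cl$ and let $t\ge Cl$. The product of $t$ values of $\omega$ at independent Haar random elements of $\SL(n,\O)$ has a continuous density, which differs from $1$ by at most $q^{-n}$.
\end{cor}

This probabilistic Waring problem was solved for finite simple groups by Larsen, Shalev and Tiep \cite{LST}, and for $\mathrm{SU}(n)$ by Avni, Glazer and Larsen \cite{AGL}. Its $p$-adic version was studied by Glazer and Hendel \cite{GlH}.

Finally we return to the flat setting, now for the action by conjugation. For $A\in\Mat(n,F)$, put $\bar k_j(A)=\inf_{z\in F}k_j(A-z)$.

\begin{cor}\label{cor-orb}
For all $A,B\in\Mat(n,F)$,
\[
\Bigl|\int_{\GL(n,\O)}\psi\bigl(\tr(\gamma A\gamma^{-1}B)\bigr)\,d\gamma\Bigr|
\le(1+3q^{-4r})\prod_{i,j=1}^rq^{-(\bar k_i(A)+\bar k_j(B))_+}.
\]
\end{cor}

\subsection{An outline of the argument}
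We use nothing about $\pi$ except Schur's lemma and its restrictions to abelian subgroups that look like spaces of matrices. We call these subgroups blocks.

\emph{1) Comparison of two blocks.} By Schur's lemma, the spectral measure of a block can be computed on any non-zero subspace, provided the block is conjugated at random. We take for this subspace an eigenspace of a second, smaller block. Whatever their relative position, a large part of the first block commutes with the second. Hence a typical spectral matrix is at least as large as one conditioned to contain a prescribed corner. This is the main new step.

\emph{2) Concentration.} Random row and column operations spread the prescribed corner over the whole matrix. This gives Theorem \ref{thm-conc} and a sharp bound for a Laplace transform of the singular numbers.

\emph{3) Reduction to blocks.} The classical device of averaging over commutators bounds $|\tau_\pi(g)|^{1/\beta}$ by this Laplace transform, once the vectors defining the commutators are adapted to $g$.

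\subsection{Organization of the paper}
In \S\ref{sec-pre} we collect facts on matrices over $F/\O$ and introduce blocks. Steps 1 and 2 occupy \S\ref{sec-conc}. In \S\ref{sec-red} we carry out Step 3 and prove Theorems \ref{thm-GL}, \ref{thm-Sp} and Proposition \ref{prop-sharp}. Theorem \ref{thm-dim} is proved in \S\ref{sec-dim}, and the corollaries in \S\ref{sec-appl}. The Appendix contains a factorization lemma, which is needed only in \S\S\ref{sec-dim}--\ref{sec-appl}.

\section{Preliminaries}\label{sec-pre}

\subsection{Conventions}
We put $V=\O^n$ and $\varpi^\infty=0$. A \emph{summand} is a direct summand of $V$ or of $V^*$. Intersections of summands and annihilators of submodules are summands. The \emph{saturation} of a submodule is the smallest summand containing it. Vectors are \emph{independent} if their reductions modulo $\varpi$ are linearly independent. In the symplectic case, $\langle\cdot,\cdot\rangle$ is the form on $V$; every basis of an isotropic summand extends to a symplectic basis.

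When $\pi$ is fixed, $\tau$ denotes the normalized trace on its space, and $\tau(g)=\tau_\pi(g)$.

\subsection{Matrices over $F/\O$}
For $Y\in\Mat(a\times b,F/\O)$, put $\ell(Y)=\sum_ik_i(Y)$. Thus $\ell(\varpi^hY)=\sum_i(k_i(Y)-h)_+$.

\begin{lem}\label{lem-mat}
\begin{enumerate}
\item[(i)] For $k\ge1$, we have $k_i(Y)\ge k$ if and only if the module spanned by the columns (equivalently, the rows) of $\varpi^{k-1}Y$ needs at least $i$ generators. Passing to a submatrix does not increase any $k_i$.
\item[(ii)] If $x$ is Haar random in $\O^b$, then $Yx$ is uniform on a group of order $q^{\ell(Y)}$. The same holds for multiplication by a random row.
\item[(iii)] At most $q^{(a+b)L}$ matrices of size $a\times b$ satisfy $\ell(Y)\le L$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion of (i), and (ii), follow from the diagonal form. Submodules and quotients of a finite $\O$-module need no more generators than the module itself, which gives the rest of (i).

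For (iii), the quotient of $(F/\O)^a$ by a finite submodule is again isomorphic to $(F/\O)^a$, and so has at most $q^a$ simple submodules. Counting composition series, we find at most $q^{aL}$ submodules of length $L$. If $\ell(Y)\le L$, the $b$ columns of $Y$ lie in one of them.
\end{proof}

By (iii),
\begin{equation}\label{eq-zeta}
\zeta:=\sum_{W\in\Mat(r,F/\O)}q^{-6r\ell(W)}\le(1-q^{-4r})^{-1},\qquad\text{so}\qquad \zeta^2\le1+3q^{-4r}.
\end{equation}

\subsection{Blocks}
A \emph{block of size $a\times b$} is a pair $\B=(X,\Xi)$ of summands of ranks $a$ and $b$, of the following kind.
\begin{itemize}
\item In the linear case, $X\subset V$, $\Xi\subset V^*$ and $\Xi(X)=0$. We write $x\cdot\xi$ for the map $v\mapsto\xi(v)x$.
\item In the symplectic case, $X,\Xi\subset V$, the sum $X\oplus\Xi$ is direct, and it is an isotropic summand. For any $x,\xi\in V$ we write $x\cdot\xi$ for the map $v\mapsto\langle\xi,v\rangle x+\langle x,v\rangle\xi$.
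\end{itemize}
In both cases
\[
N(\B)=1+\Span\{x\cdot\xi:\ x\in X,\ \xi\in\Xi\}
\]
is an abelian subgroup of $G$ isomorphic to $X\otimes\Xi$. Its characters are given by $1+x\cdot\xi\mapsto\psi(Y(x,\xi))$, where $Y:X\times\Xi\to F/\O$ is bilinear. After a choice of bases, $Y$ is an $a\times b$ matrix.

Fix an irreducible $\pi$, and let $\Pi^\B_Y$ be the projection onto the eigenspace of $N(\B)$ corresponding to $Y$. The \emph{spectral matrix} of $\B$ is the random matrix equal to $Y$ with probability $\tau(\Pi^\B_Y)$.

The group $G$ acts transitively on blocks of a given size with chosen bases. Hence the law of the spectral matrix depends only on the size, and is invariant under $\GL(a,\O)\times\GL(b,\O)$. For size $a\times a$, we denote this random matrix by $Y_a$. Passing to a sub-block corresponds to passing to a submatrix. The group $N$ contains the group of a block of size $10r\times10r$. Therefore, up to a unit factor, $Y_{10r}$ may be realized as a submatrix of $Y_\pi$.

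\begin{lem}\label{lem-corner}
If $\PP(Y_\pi=Y)>0$, then $Y_r$ takes with positive probability a value with singular numbers $k_1(Y),\dots,k_r(Y)$.
\end{lem}

\begin{proof}
The law of $Y_\pi$ is invariant under two-sided multiplication by $\GL(m,\O)$ in the linear case, and under congruence in the symplectic case. So we may assume that $Y$ is diagonal, with entries of non-increasing order. (Symmetric matrices are diagonalizable by congruence over $\O$ when $q$ is odd \cite[Lemma 2.7]{BQ}.) In the linear case, take the upper left corner. In the symplectic case, $Y$ is a form on a Lagrangian summand with basis $e_1,\dots,e_m$. Take $X=\Span(e_i:i\le r)$ and $\Xi=\Span(e_i+e_{r+i}:i\le r)$.
\end{proof}

\section{Concentration of the spectral matrix}\label{sec-conc}

In this section $\pi$ is irreducible, and the two groups are treated together.

\subsection{A comparison inequality}
Call a non-negative function $f$ on matrices over $F/\O$, of all sizes, \emph{monotone} if it depends only on the non-zero singular numbers and is non-increasing in each of them. Write
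\[
Y_{7r}=\begin{pmatrix}Y_{11}&Y_{12}\\Y_{21}&Y_{22}\end{pmatrix},
\]
with $Y_{11}$ of size $r\times r$ and $Y_{22}$ of size $6r\times6r$.

\begin{prop}\label{prop-comp}
If $f$ is monotone and $\PP(Y_r=\eta)>0$, then
\[
\E f(Y_{10r})\le\E\bigl[f(Y_{22})\mid Y_{11}=\eta\bigr].
\]
\end{prop}

\begin{proof}
For a block $\B$, put $f(\B)=\sum_Yf(Y)\Pi^\B_Y$. Fix a block $\B_0=(X_0,\Xi_0)$ of size $r\times r$ and put $\Pi=\Pi_\eta^{\B_0}\neq0$. Let $\B_1$ have size $10r\times10r$. By Schur's lemma, $\int_Gf(\gamma\B_1)\,d\gamma$ is the scalar operator $\E f(Y_{10r})$. Hence
\begin{equation}\label{eq-schur}
\tau(\Pi)\,\E f(Y_{10r})=\int_G\tau\bigl(\Pi f(\gamma\B_1)\bigr)\,d\gamma .
\end{equation}

We claim that every block $\B=(X,\Xi)$ of size $10r\times10r$ has a sub-block $\B'=(X',\Xi')$ of size $6r\times6r$ such that $(X_0\oplus X',\Xi_0\oplus\Xi')$ is a block.

In the linear case, the summand of $X$ annihilated by $\Xi_0$ has rank at least $9r$. It therefore contains a summand $X'$ of rank $6r$ independent of $X_0$. We choose $\Xi'$ in the same way.

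In the symplectic case, put $L_0=X_0\oplus\Xi_0$, of rank $2r$. Both $X\cap L_0^\perp$ and $\Xi\cap L_0^\perp$ have rank at least $8r$. Choose $X'\subset X\cap L_0^\perp$ of rank $6r$ independent of $L_0$. Modulo $\varpi$, the space $\Xi$ meets $X'$ trivially, so it meets $L_0\oplus X'$ in dimension at most $2r$. Hence we can choose $\Xi'\subset\Xi\cap L_0^\perp$ of rank $6r$ independent of $L_0\oplus X'$. The claim follows.

By Lemma \ref{lem-mat}(i), $f(\B)\le f(\B')$ as operators. Since $\B_0$ and $\B'$ are the diagonal parts of one block of size $7r\times7r$,
\[
\tau\bigl(\Pi f(\B)\bigr)\le\tau\bigl(\Pi f(\B')\bigr)=\tau(\Pi)\,\E\bigl[f(Y_{22})\mid Y_{11}=\eta\bigr].
\]
Substitute this into \eqref{eq-schur} and divide by $\tau(\Pi)$.
\end{proof}

Conditioned on $Y_{11}=\eta$, the law of $Y_{7r}$ is still invariant under adding multiples of the first $r$ rows to the other rows, and likewise for columns. Let $A\in\Mat(6r\times r,\O)$ and $B\in\Mat(r\times6r,\O)$ be Haar random, independent of each other and of $Y_{7r}$. Then Proposition \ref{prop-comp} gives
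\begin{equation}\label{eq-comp}
\E f(Y_{10r})\le\E\bigl[f(R+QB)\mid Y_{11}=\eta\bigr],
\end{equation}
where
\[
R=Y_{22}+AY_{12},\qquad Q=Y_{21}+A\eta .
\]

\subsection{The top singular numbers}

\begin{lem}\label{lem-dom}
Let $i\le r$ and $k\ge1$. Let $Q\in\Mat(a\times r,F/\O)$ satisfy $k_i(Q)\ge k$, and let $R\in\Mat(a\times6r,F/\O)$ be arbitrary. If $B$ is Haar random in $\Mat(r\times6r,\O)$, then
\[
\PP\bigl(k_i(R+QB)<k\bigr)\le rq^{-5r-1}.
\]
\end{lem}

\begin{proof}
We may assume that $Q$ is diagonal. The first $i$ rows of $\varpi^{k-1}(R+QB)$ are then independent random variables. Each is uniform on a coset of a group containing $(\varpi^{-1}\O/\O)^{6r}$.

If $k_i(R+QB)<k$, then by Lemma \ref{lem-mat}(i) and Nakayama's lemma one of these rows lies in the span of the other $i-1$. That span has at most $q^{i-1}$ elements killed by $\varpi$. So it contains a proportion at most $q^{i-1-6r}$ of any coset of $(\varpi^{-1}\O/\O)^{6r}$. Sum over the $i$ rows.
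\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-conc}]
Let $i\le r$, and suppose that $k=k_i(\pi)\ge1$. By Lemma \ref{lem-corner}, $Y_r$ takes with positive probability a value $\eta$ with $k_i(\eta)=k$. Apply \eqref{eq-comp} to the indicator function of $\{k_i<k\}$, which is monotone. Use Lemma \ref{lem-dom} first for $Q^t=Y_{21}^t+\eta^tA^t$ and then for $R+QB$. We obtain
\[
\PP\bigl(k_i(Y_{10r})<k_i(\pi)\bigr)\le2rq^{-5r-1}\le rq^{-5r}.
\]
Now sum over $i\le r$ and use $r^2\le q^{2r}$. Since $k_i(Y_{10r})\le k_i(Y_\pi)\le k_i(\pi)$, we conclude that
\begin{equation}\label{eq-conc}
\PP\bigl(k_i(Y_{10r})=k_i(Y_\pi)=k_i(\pi)\text{ for all }i\le r\bigr)\ge1-q^{-3r}.\qedhere
\end{equation}
\end{proof}

\subsection{A Laplace transform}

\begin{prop}\label{prop-laplace}
For all $w_1,\dots,w_r\in\{0,1,\dots,\infty\}$,
\[
\E\prod_{j=1}^rq^{-\ell(\varpi^{w_j}Y_{10r})}\le(1+3q^{-4r})\prod_{i,j=1}^rq^{-(k_i(\pi)-w_j)_+}.
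\]
\end{prop}

\begin{proof}
Write $k_i=k_i(\pi)$ and $\Sigma=\sum_{i,j\le r}(k_i-w_j)_+$. By Theorem \ref{thm-conc}, Lemma \ref{lem-corner} and invariance, we may take $\eta=\diag(\varpi^{-k_1},\dots,\varpi^{-k_r})$ in \eqref{eq-comp}.

The function $f(Y)=\prod_jq^{-\ell(\varpi^{w_j}Y)}$ is monotone. Let $D=\diag(\varpi^{w_1},\dots,\varpi^{w_r})$, and let $Z$ be a new Haar random element of $\Mat(r\times6r,\O)$. By Lemma \ref{lem-mat}(ii), $f(Y)=\PP(DZY=0)$ for $Y$ of size $6r\times6r$. So, conditionally on $Y_{11}=\eta$, we must bound the probability that
\[
DZR+MB=0,\qquad\text{where } M=DZY_{21}+D(ZA)\eta\in\Mat(r,F/\O).
\]
Given everything except $B$, this probability is at most $q^{-6r\ell(M)}$, because $B$ has $6r$ independent columns.

Now fix $Y_{7r}$ and $Z$. Let $q^d$ be the index of $Z\O^{6r}$ in $\O^r$, which is almost surely finite. The matrix $ZA$ is Haar random in a subgroup of index $q^{rd}$ of $\Mat(r,\O)$. The group $D\,\Mat(r,\O)\,\eta$ has order $q^\Sigma$. Hence $M$ takes each value with probability at most $q^{rd-\Sigma}$, and by \eqref{eq-zeta} the average of $q^{-6r\ell(M)}$ over $A$ is at most $\zeta q^{rd-\Sigma}$.

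Finally, $q^{rd}$ is the number of $W\in\Mat(r,F/\O)$ with $WZ=0$. Therefore
\[
\E q^{rd}=\sum_W\PP(WZ=0)=\zeta .
\]
The total is at most $\zeta^2q^{-\Sigma}$.
\end{proof}

\section{Reduction of characters to spectral matrices}\label{sec-red}

\subsection{Vectors adapted to a matrix}

\begin{lem}\label{lem-adapt}
Let $g\in\Mat(n,\O)$. There are independent vectors $x_1,y_1,\dots,x_r,y_r\in V$ and numbers $w_j\in\{0,1,\dots,\infty\}$, with $w_j\le v_j(g)$, such that
\begin{equation}\label{eq-adapt}
gx_j\in\varpi^{w_j}y_j+\Span(x_1,y_1,\dots,x_{j-1},y_{j-1},x_j),\qquad 1\le j\le r.
\end{equation}
\end{lem}

\begin{proof}
Write $v_j=v_j(g)$. Let $t$ be the largest index $\le4r$ with $v_t<v_{t+1}$, and put $t=0$ if there is none.

Suppose first that $t\geq1$. Choose $z\in\O$ with $-k_{t+1}(g-z)>v_t$. There are bases $(e_i)$ and $(f_i)$ of $V$ with $(g-z)e_i=\varpi^{u_i}f_i$, where $u_i=-k_i(g-z)\le v_i$. In particular, $u_j<u_i$ whenever $j\le t<i$.

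Choose successively $x_j\in e_j+\Span(e_i:i>t)$, for $j\le t$, so that $f_1,\dots,f_t,x_1,\dots,x_t$ are independent. This is possible because, modulo $\varpi$, an affine space of dimension $n-t\ge2t$ is not contained in a subspace of dimension less than $2t$. Then $(g-z)x_j=\varpi^{u_j}y_j$ with $y_j\equiv f_j\bmod\varpi$. This settles the indices $j\le\min(t,r)$, with $w_j=u_j$.

Now let $t<j\le r$. By the choice of $t$, we have $v_{4j-3}=v_j$. Let $U$ be the span of the $2(j-1)$ vectors already chosen, and write $V=U\oplus U'$. Let $g'$ be the map $U'\to V\to V/U=U'$ induced by $g$. Let $w_j$ be the supremum of those $h$ for which $g'$ is scalar modulo $\varpi^h$, and choose $z$ with $g'\equiv z\bmod\varpi^{w_j}$. Modulo $\varpi^{w_j}$, the matrix $g-z$ is congruent to a matrix of rank at most $4(j-1)$. Hence $w_j\le v_{4j-3}=v_j$.

If $w_j=\infty$, take any independent $x_j,y_j\in U'$. Otherwise $T=\varpi^{-w_j}(g'-z)$ is not scalar modulo $\varpi$. So there is $x_j\in U'$ such that $x_j$ and $y_j=Tx_j$ are independent.
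\end{proof}

In the next two subsections we fix $g\in G$, take $x_j,y_j,w_j$ from this lemma, and put $U=\Span(x_1,y_1,\dots,x_r,y_r)$. Since $w_j\le v_j(g)$, Proposition \ref{prop-laplace} reduces Theorems \ref{thm-GL} and \ref{thm-Sp} to the inequality
\begin{equation}\label{eq-goal}
|\tau(g)|^{1/\beta}\le\E\prod_{j=1}^rq^{-\ell(\varpi^{w_j}Y_{10r})}.
\end{equation}

\subsection{The case of $\GL(n,\O)$}

\begin{proof}[Proof of Theorem \ref{thm-GL}]
Extend $U$ to a summand $U_1=U\oplus X$, with $X$ of rank $10r$. The annihilator of $U_1+g^{-1}U_1$ has rank at least $n-24r$. Let $\Xi$ be a summand of rank $10r$ in it, and put
\[
H=\Bigl\{1+\sum_{j=1}^rx_j\cdot\xi_j:\ \xi_j\in\Xi\Bigr\}.
\]
We have $g(x\cdot\xi)g^{-1}=gx\cdot(\xi g^{-1})$. So both $H$ and $gHg^{-1}$ lie in the abelian group of the block $(U_1,U_1^\perp)$, where $U_1^\perp$ is the annihilator of $U_1$. Hence $u\mapsto u^{-1}gug^{-1}$ is a homomorphism on $H$, and
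\[
\Pi=\int_H\pi(u^{-1}gug^{-1})\,du
\]
is an orthogonal projection. Integrating the identity $\tau(g)=\tau(u^{-1}gug^{-1}\cdot g)$, we get $\tau(g)=\tau(\Pi\pi(g))$. Thus $|\tau(g)|\le\tau(\Pi)$.

Let $\Y:U_1\times U_1^\perp\to F/\O$ be the spectral matrix of this block. Then $\tau(\Pi)$ is the probability that
\begin{equation}\label{eq-event}
\Y(gx_j,\xi g^{-1})=\Y(x_j,\xi)\qquad\text{for all }j\le r,\ \xi\in\Xi .
\end{equation}
The law of $\Y$ is invariant under $\GL(U_1)$. So we may compose $\Y$ with the random automorphism that fixes $X$ and all $x_j$, and sends $y_j$ to $y_j+z_j$, where the $z_j\in X$ are independent and Haar random.

By \eqref{eq-adapt}, the $j$-th condition in \eqref{eq-event} then prescribes the linear form $\xi\mapsto\varpi^{w_j}\Y(z_j,\xi g^{-1})$ in terms of $\Y$ and $z_1,\dots,z_{j-1}$. Given these, it holds with probability at most $q^{-\ell(\varpi^{w_j}Y)}$, where $Y$ is the restriction of $\Y$ to $X\times\Xi g^{-1}$. The pair $(X,\Xi g^{-1})$ is a block of size $10r\times10r$, so \eqref{eq-goal} follows.
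\end{proof}

\subsection{The case of $\Sp(n,\O)$}
Let $L$ be an isotropic summand, and put
\[
Z_L=1+\Span\{x\cdot\xi:\ x,\xi\in L\}.
\]
The characters of this abelian group have the form $1+x\cdot\xi\mapsto\psi(Y(x,\xi))$, with $Y$ a symmetric bilinear form on $L$. Let $\Pi_Y$ be the corresponding projections, and let $\Y$ be the random form with law $\tau(\Pi_Y)$.

Let $R_L\subset G$ be the group of elements acting trivially on $L$ and on $L^\perp/L$. It centralizes $Z_L$. It contains $1+p\cdot\xi$ for all $p\in L^\perp$ and $\xi\in L$. The map
\[
\varphi:R_L\to\mathrm{Hom}(L^\perp,L),\qquad \varphi(u)=(u-1)|_{L^\perp},
\]
is a homomorphism, and $\varphi(1+p\cdot\xi)=\langle p,\cdot\,\rangle\xi$.

\begin{lem}\label{lem-heis}
For $u\in R_L$,
\[
|\tau(u)|\le\PP\bigl(\Y(\varphi(u)p,\xi)=0\text{ for all }p\in L^\perp,\ \xi\in L\bigr).
\]
\end{lem}

\begin{proof}
Let $T=1+p\cdot\xi$ and $z=1+(\varphi(u)p)\cdot\xi\in Z_L$. Then $uTu^{-1}=1+(up)\cdot\xi=Tz$, that is, $T^{-1}uT=zu$. Since $\pi(T)$ commutes with $\Pi_Y$,
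\[
\tau(\Pi_Y\pi(u))=\psi\bigl(Y(\varphi(u)p,\xi)\bigr)\,\tau(\Pi_Y\pi(u)).
\]
So $\tau(\Pi_Y\pi(u))=0$ unless $Y(\varphi(u)p,\xi)=0$ for all $p$ and $\xi$. Sum over $Y$, using $|\tau(\Pi_Y\pi(u))|\le\tau(\Pi_Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Sp}]
Modulo $\varpi$, the space $U$ lies in a non-degenerate subspace of at most twice its dimension. Lifting it, we obtain a summand $W\supset U$, of rank at most $4r$, on which the form is unimodular.

There is a summand $\Xi\subset(W+g^{-1}W)^\perp$ of rank $20r$ with
\[
\langle\Xi,\Xi\rangle=\langle\Xi,g\Xi\rangle=0 .
\]
Indeed, it suffices to find such a subspace over $F$ and intersect it with $V$. Suppose that $j<20r$ basis vectors have been chosen. The next one must satisfy $3j$ further linear conditions, lie in a complement of the span of the previous ones, and be a zero of the quadratic form $\langle\xi,g\xi\rangle$. The space available has dimension at least $n-8r-4j\ge5$. Every quadratic form in five variables over $F$ has a non-trivial zero \cite[Ch.~VI]{Lam}, so the construction continues.

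Let $L$ be the saturation of $\Xi+g\Xi$. It is isotropic, and $W\subset L^\perp$. Let $H$ be the closed subgroup generated by the elements $1+x_j\cdot\xi$, where $j\le r$ and $\xi\in\Xi$. Both $H$ and $gHg^{-1}$ lie in $R_L$.

Put $K=\int_H\pi(ugu^{-1})\,du$. Then $\tau(K)=\tau(g)$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq-CS}
|\tau(g)|^2\le\tau(KK^*)=\int_H\tau(gug^{-1}u^{-1})\,du .
\end{equation}
The map $u\mapsto\varphi(gug^{-1}u^{-1})=\varphi(gug^{-1})-\varphi(u)$ is a homomorphism on $H$. It therefore sends Haar measure to the law of
\[
\phi=\sum_{j=1}^r\bigl(\langle gx_j,\cdot\,\rangle g\xi_j-\langle x_j,\cdot\,\rangle\xi_j\bigr),
\]
where $\xi_1,\dots,\xi_r\in\Xi$ are independent and Haar random.

Since $W$ is unimodular, there are $p_1,\dots,p_r\in W$ with $\langle x_j,p_a\rangle=0$ and $\langle y_j,p_a\rangle=\delta_{ja}$. By \eqref{eq-adapt},
\[
\phi(p_a)\in\varpi^{w_a}g\xi_a+\Span(g\xi_j:j>a),
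\]
with coefficients that do not depend on the $\xi_j$. By \eqref{eq-CS} and Lemma \ref{lem-heis}, $|\tau(g)|^2$ is at most the probability that $\Y(\phi(p_a),\cdot)=0$ on $L$ for all $a$. Here $\Y$ is independent of the $\xi_j$.

Fix $\Y$ and reveal $\xi_r,\xi_{r-1},\dots,\xi_1$ in this order. The $a$-th condition holds with conditional probability at most $q^{-\ell(\varpi^{w_a}Y')}$, where $Y'$ is the restriction of $\Y$ to $g\Xi\times L$. Split $g\Xi$ into two summands of rank $10r$. They form a block whose spectral matrix is a submatrix of $Y'$. This proves \eqref{eq-goal}.
\end{proof}

\subsection{Sharpness of the bounds}
We use two integrals computed in \cite[Lemma 4.2 and Proposition 4.5]{BQ}. If $|x|=q^l$, then
\[
\int_{\O^2}\psi(xyz)\,dy\,dz=q^{-l_+},\qquad\text{and, for odd $q$,}\qquad\Bigl|\int_\O\psi(xz^2)\,dz\Bigr|^2=q^{-l_+}.
\]

\begin{proof}[Proof of Proposition \ref{prop-sharp}]
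Taking $z=1$ shows that $v_j(g)\ge-k_j(A)$ for $j\le m$. Equality holds because $A$ is a submatrix of every $g-z$.

We have $\tau(g)=\E\,\psi(\tr AY_\pi)$. By invariance we may write $Y_\pi=\gamma Y\gamma'$, where $Y$ is random and diagonal, and $\gamma$ is Haar random in $\GL(m,\O)$ and independent of $Y$. In the linear case $\gamma'$ is an independent copy of $\gamma$; in the symplectic case $\gamma'=\gamma^t$.

Only the first $r$ rows of $\gamma$ and the first $r$ columns of $\gamma'$ occur in the trace. As in \cite[\S7]{BQ}, we replace them by vectors with independent Haar entries. Such $r$ vectors fail to be independent with probability at most $q^{r-m}$, so the error is at most $4q^{r-m}$. The expectation given $Y$ now factors, and equals
\[
\prod_{i=1}^m\prod_{j=1}^rq^{-\beta(k_i(Y)-v_j(g))_+}.
\]
In the symplectic case we have used that $a$ and $-a$ contribute complex conjugate factors.

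By Theorem \ref{thm-conc}, outside an event of probability at most $q^{-3r}$, the factors with $i\le r$ multiply to $\Phi_\pi(g)^\beta$. The other factors equal $1$ unless $k_{r+1}(Y)>v_1(g)$. In that case both the full product and $\Phi_\pi(g)^\beta$ lie in $[0,q^{-\beta r}]$. The total error is at most $4q^{r-m}+q^{-3r}+q^{-\beta r}\le2q^{-\beta r}$.
\end{proof}

\section{Dimensions of irreducible representations}\label{sec-dim}

Put $N(h)=N\cap S(h)$. The following lemma is proved in the Appendix.

\begin{lem}\label{lem-gen}
For every $h\ge0$ there are subgroups $H_1,\dots,H_{100}$, each conjugate in $G$ to a subgroup of $N(h)$, such that $S(h)=H_1H_2\cdots H_{100}$.
\end{lem}

In particular, $\pi$ is trivial on $S(h)$ if and only if $\lambda_h(\pi)=0$.

\begin{lem}\label{lem-span}
Let $\sigma$ be a finite direct sum of irreducible representations $\pi$ of $G$, all with $\lambda_h(\pi)\le L$. Then the linear span of $\sigma(S(h))$ has dimension at most $q^{100nL}$.
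\end{lem}

\begin{proof}
The characters of $N(h)$ occurring in $\sigma$ correspond to matrices $\varpi^hY$ with $\ell(\varpi^hY)\le L$. By Lemma \ref{lem-mat}(iii), there are at most $q^{nL}$ of them. So each $\sigma(H_i)$ spans a space of dimension at most $q^{nL}$. Now use Lemma \ref{lem-gen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dim}]
Write $k_i=k_i(\pi)$ and $\lambda=\lambda_0(\pi)$. By Burnside's theorem, $\pi(G)$ spans a space of dimension $\chi(1)^2$. In the symplectic case $G=S(0)$, and Lemma \ref{lem-span} gives the upper bound in \eqref{eq-dim}.

In the linear case, $G$ is the product of $S(0)$ and the group of matrices $\diag(t,1,\dots,1)$, $t\in\O^\times$. If $t\equiv1\bmod\varpi^{k_1}$, such a matrix is central modulo $S(k_1)$, so it acts by a scalar. Hence $\chi(1)^2\le q^{k_1+100n\lambda}$, and the upper bound follows since $k_1\le\lambda$.

For the lower bound we may assume that $\lambda\ge1$. By \eqref{eq-conc}, $Y_{10r}$ takes with positive probability a value $Y$ with $\ell(Y)\ge k_1+\dots+k_r\ge\lambda/100$. All matrices $Y\gamma$, with $\gamma\in\GL(10r,\O)$, then occur as well. Invertible matrices have additive Haar measure greater than $1/4$. So, by Lemma \ref{lem-mat}(ii), the number of distinct matrices $Y\gamma$ is at least
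\[
q^{10r\ell(Y)}/4\ge q^{8r\ell(Y)}\ge q^{n\lambda/2500}.
\]

Next, $1+3q^{-4r}<q^{1/2}$, and either $\Phi_\pi(g)=1$ or $\Phi_\pi(g)\le q^{-1}$. So Theorems \ref{thm-GL} and \ref{thm-Sp} give $|\tau(g)|\le\Phi_\pi(g)^{1/4}$. The numbers $(k_i-v_j(g))_+$ are non-increasing in $i$ and in $j$. Their sum over $i\le m$, $j\le n$ is therefore at most $mn/r^2\le2\cdot10^4$ times their sum over $i,j\le r$. This proves \eqref{eq-all}.

Keeping only the indices $j$ with $v_j(g)=0$, we get $|\tau(g)|\le q^{-c\lambda\supp(g)}$. Together with \eqref{eq-dim}, this gives the last assertion.
\end{proof}

\section{Applications}\label{sec-appl}

\subsection{Products of conjugacy classes}
We use the Fourier method of Diaconis and Shahshahani \cite{DS} in the following form.

\begin{lem}\label{lem-mix}
Let $\mu$ be a probability measure on $S(h)$. Suppose that the operator norms satisfy $\|\pi(\mu)\|\le q^{-102n\lambda_h(\pi)}$ for all irreducible representations $\pi$ of $G$. Then $\mu$ has a continuous density, which differs from $1$ by at most $q^{-n}$.
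\end{lem}

\begin{proof}
For each non-trivial irreducible representation $\rho$ of $S(h)$, choose an irreducible $\pi_\rho$ of $G$ containing it. Then $\lambda_h(\pi_\rho)\ge1$ and $\|\rho(\mu)\|\le\|\pi_\rho(\mu)\|$. By Lemma \ref{lem-span}, the sum of $(\dim\rho)^2$ over those $\rho$ with $\lambda_h(\pi_\rho)=L$ is at most $q^{100nL}$. Hence
\[
\sum_{\rho\ne1}(\dim\rho)^2\|\rho(\mu)\|\le\sum_{L\ge1}q^{-2nL}\le q^{-n}.
\]
The Fourier series of $\mu$ therefore converges uniformly, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-class}]
Since $g$ is scalar modulo $\varpi^v$, its conjugates lie in $gS(v)$. Let $\mu$ be the law of the product of $t$ random conjugates, multiplied on the left by $g^{-t}$. It is a measure on $S(v)$, and $\pi(\mu)=\tau_\pi(g)^t\pi(g)^{-t}$ by Schur's lemma. By \eqref{eq-all}, $|\tau_\pi(g)|\le q^{-cs\lambda_v(\pi)}$. So Lemma \ref{lem-mix} applies when $t\ge102n/(cs)$.

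For the converse, write $g=z+\varpi^vM$, where $M$ has rank $s$ modulo $\varpi$. The quotient of two products of $t$ conjugates of $g$ has the form $1+\varpi^vM'$, where $M'$ has rank at most $2ts$ modulo $\varpi$. If these products fill the coset, then $u(\varpi^v)$ is such a quotient, and so $2ts\ge m$.
\end{proof}

\subsection{Word measures}
Here $G=\GL(n,\O)$. Let $g$ be the value of $\omega$ at independent Haar random elements of $\SL(n,\O)$. Put $a=\lfloor n/(4l)\rfloor\ge1$ and $j_0=\lceil a/2\rceil$. The next proof adapts to $\O$ the method of exposing trajectories, familiar over finite fields; see \cite{LST,EJ}.

\begin{lem}\label{lem-word}
For every integer $h\ge1$, we have $\PP(v_{j_0}(g)\ge h)\le2q^{-nah/8}$.
\end{lem}

\begin{proof}
For a summand $U$, let $\val(x/U)$ be the valuation of the image of $x$ in $V/U$. We expose the random matrices gradually. At each moment we have a summand $U$ and, for each letter $b$ (a generator or its inverse), a summand $D_b\subset U$ on which $b$ is known, with $bD_b=D_{b^{-1}}$. Initially all of them are zero.

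We perform $a$ runs. The $j$-th run starts by choosing $x_j$ with $\val(x_j/U)=0$ and adjoining it to $U$. It then applies the letters of $\omega$ to $x_j$ one at a time, as follows.

Let $y\in U$ be the current vector and $b$ the current letter. Write $y=\varpi^dy'+y''$, with $d=\val(y/D_b)$, $y'\in U$ and $y''\in D_b$. Expose $by'$ and put $\delta=\val(by'/U)$. Then adjoin $y'$ to $D_b$, adjoin $by'$ to $D_{b^{-1}}$, and replace $U$ by the saturation of $U+\O by'$.

The rank of $U$ never exceeds $a(l+1)\le n/2$. Given the past, $by'$ is a Haar random vector conditioned to be independent of $D_{b^{-1}}$, so its density is at most $2$. Hence $\PP(\delta\ge i\mid\text{past})\le2q^{-in/2}$, and
\begin{equation}\label{eq-delta}
\E\bigl[q^{n\delta/4}\mid\text{past}\bigr]\le1+4q^{-n/4}.
\end{equation}

With $U$ taken before the step, $\val(by/U)=d+\delta$. The next letter $b'$ is not $b^{-1}$, so $D_{b'}$ is still contained in this $U$. The next value of $d$ is therefore at most $d+\delta$. The first value of $d$ in a run is $0$.

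Let $\Delta_j$ be the sum of the numbers $\delta$ in the $j$-th run, and let $U_j$ be the value of $U$ just before its last step. We have shown that $\val(gx_j/U_j)\le\Delta_j$. The summand $U_j$ contains $x_1,\dots,x_j$ and $gx_1,\dots,gx_{j-1}$. So, for every $z\in\O$, the image of $g-z$ in $V/\varpi^hV$ has length at least $\sum_j(h-\Delta_j)$.

If $v_{j_0}(g)\ge h$, then for some $z$ this length is at most $(j_0-1)h\le ah/2$. Hence $\sum_j\Delta_j\ge ah/2$. There are at most $n$ steps in all, and $(1+4q^{-n/4})^n\le2$. The lemma follows from \eqref{eq-delta} and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-word}]
Let $\pi$ be irreducible with $\lambda=\lambda_0(\pi)\ge1$, and put $h=\lfloor\lambda/n\rfloor+1$. If $v_{j_0}(g)<h$, then for every $j\le j_0$,
\[
\sum_i(k_i(\pi)-v_j(g))_+\ge\lambda-m\lambda/n\ge\lambda/2 .
\]
In that case $|\tau_\pi(g)|\le q^{-ca\lambda/4}$ by \eqref{eq-all}. By Lemma \ref{lem-word},
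\[
|\E\,\tau_\pi(g)|\le q^{-ca\lambda/4}+2q^{-a\lambda/8}\le q^{-ca\lambda/8}\le q^{-cn\lambda/(64l)},
\]
provided that $n/l$ exceeds an absolute constant. The law of $g$ is invariant under conjugation by $G$, so $\E\,\pi(g)$ is the scalar $\E\,\tau_\pi(g)$. Apply Lemma \ref{lem-mix} on $S(0)$ to the $t$-fold convolution of this law.
\end{proof}

\subsection{Orbital integrals}

\begin{proof}[Proof of Corollary \ref{cor-orb}]
Neither side changes if $(A,B)$ is replaced by $(\varpi^bA,\varpi^{-b}B)$. So we may assume that, for some $h\ge1$, both $\varpi^{-h}A$ and $\varpi^{2h}B$ are integral.

Then $1+Z\mapsto\psi(\tr ZB)$ is a character of the normal subgroup $1+\varpi^h\Mat(n,\O)$. Let $\pi$ be an irreducible representation of $\GL(n,\O)$ containing it. By Clifford's theorem, the integral equals $\tau_\pi(1+A)$. Moreover, $v_i(1+A)=-\bar k_i(A)\ge h$.

Apply Lemma \ref{lem-adapt} to $\varpi^{2h}B$. Choose covectors $y_i^*$ that kill all $x_j$ and satisfy $y_i^*(y_j)=\delta_{ij}$. The $r\times r$ matrix $T=(y_i^*(Bx_j))$ is triangular, with diagonal entries $\varpi^{w_j-2h}$, where $2h-w_j\ge\bar k_j(B)$.

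Restrict our character to the group of the block $(\Span(x_j),\Span(y_i^*))$. We see that the spectral matrix of this block takes, with positive probability, a value $Y$ with $\varpi^hY\equiv\varpi^hT^t$. The length of the image of a triangular matrix is at least the sum of the lengths for its diagonal entries. So, for every $h'\ge h$,
\[
\sum_{j\le r}(k_j(\pi)-h')_+\ge\ell(\varpi^{h'}T)\ge\sum_{j\le r}(\bar k_j(B)-h')_+ .
\]
Take $h'=-\bar k_i(A)$ for $i=1,\dots,r$, and apply Theorem \ref{thm-GL}.
\end{proof}

\section{Appendix}

We prove Lemma \ref{lem-gen}. The identities below are variants of Whitehead's lemma and of the commutator factorizations of Dennis and Vaserstein \cite{DV}. What matters for us is that the subgroups do not depend on the element being factored.

\subsection{The case of $\GL(n,\O)$}
The argument in this subsection works for all $n\ge2$. By a \emph{factor} we mean a conjugate of a group $1+\varpi^h\Mat(I\times J,\O)$, where $I,J\subset\{1,\dots,n\}$ are disjoint and have at most $n/2$ elements each. A set \emph{costs $b$} if it is contained in a product of $b$ fixed factors. A matrix has \emph{level $h$} if it is invertible and congruent to $1$ modulo $\varpi^h$.

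\emph{Step 1.} Let $I,I'$ be disjoint sets of equal size, and let $e_{12}(\cdot)$, $e_{21}(\cdot)$ be the corresponding elementary block matrices. If $a=1+x$ has level $h$, then
\begin{equation}\label{eq-white}
\diag(a,a^{-1})=e_{21}(-xa^{-1})\cdot e_{12}(1)e_{21}(x)e_{12}(-1)\cdot e_{12}(a^{-1}x).
\end{equation}
So the set of these matrices costs $3$. For a fixed $\gamma\in\GL(I,\O)$,
\[
\diag(a\gamma a^{-1}\gamma^{-1},1)=\diag(a,a^{-1})\cdot\diag(\gamma,1)\diag(a^{-1},a)\diag(\gamma,1)^{-1}.
\]
So the set of commutators $a\gamma a^{-1}\gamma^{-1}$, with $a$ of level $h$, costs $6$.

\emph{Step 2.} Let $u$ be an upper unitriangular matrix of level $h$, supported on an interval $I$ of size $s\le n/2$. Two factors, one for the odd rows and one for the even rows, clear its first superdiagonal. Assume that this has been done.

Let $J$ be the nilpotent Jordan block of size $s$, and put $\gamma=1+J$ and $T=u\gamma-1$. Then $T$ is strictly upper triangular, has ones on the first superdiagonal, and is congruent to $J$ modulo $\varpi^h$. The matrix $a$ with columns $ae_j=T^{s-j}e_s$ is unitriangular of level $h$ and satisfies $Ta=aJ$. Hence $u=a\gamma a^{-1}\gamma^{-1}$. The set of all the original matrices $u$ therefore costs $8$.

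Now split $\{1,\dots,n\}$ into three intervals of size at most $n/2$. We find that the whole upper unitriangular group of level $h$ costs $3+3\cdot8=27$. The same holds for the lower one.

\emph{Step 3.} A diagonal matrix $\diag(d_1,\dots,d_n)\in S(h)$ is the product of $\diag(c_1,c_1^{-1},c_3,c_3^{-1},\dots)$ and $\diag(1,c_2,c_2^{-1},\dots)$, where $c_i=d_1\cdots d_i$. By \eqref{eq-white}, these matrices cost $6$.

\emph{Step 4.} For $h\ge1$, every element of $S(h)$ is a product of lower unitriangular, diagonal and upper unitriangular matrices of level $h$. For $h=0$ the same holds after multiplication on the left by an upper unitriangular matrix. Indeed, adding later rows to earlier ones makes the leading principal minors units, one after another.

So $S(h)$ costs $3\cdot27+6=87$. Each factor is conjugate to a subgroup of $N(h)$, and the lemma follows in the linear case.

\subsection{The case of $\Sp(n,\O)$}
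Let $N^-$ be the transpose of $N$, and let $M\cong\GL(m,\O)$ be the block diagonal subgroup. An element of $S(h)$ whose upper left block is invertible lies in $N^-(h)M(h)N(h)$, where $(h)$ denotes intersection with $S(h)$. For $h\ge1$ this covers all of $S(h)$.

For $h=0$ and $g\in G$, there is $u\in N$ such that $ug$ has invertible upper left block. To see this, work over the residue field, and let $L$ be the Lagrangian fixed pointwise by $N$. It suffices to find a Lagrangian transversal to both $L$ and $gL$. In a suitable symplectic basis,
\[
L=\Span(e_1,\dots,e_m),\qquad gL=\Span(e_1,\dots,e_k,f_{k+1},\dots,f_m),
\]
and we may take $\Span(f_1,\dots,f_k,e_{k+1}+f_{k+1},\dots,e_m+f_m)$.

By the linear case, the elements of $M(h)$ with determinant $1$ in $\GL(m,\O)$ form a product of $87$ factors. Each of these is the level $h$ part of the group of a block, hence is conjugate in $G$ to a subgroup of $N(h)$. The remaining matrices $\diag(t,1,\dots,1)\in M(h)$ act as $\diag(t,t^{-1})$ on a hyperbolic plane, and need three more subgroups by \eqref{eq-white}. Altogether we have used at most $3+87+3\le100$ subgroups. \qed

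\end{document}
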